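\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand\CC{{\mathbb C}}
\newcommand\RR{{\mathbb R}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\PP{{\mathbb P}}
\newcommand\calH{{\mathcal H}}
\newcommand\calL{{\mathcal L}}
\newcommand\calM{{\mathcal M}}
\newcommand\calS{{\mathcal S}}
\newcommand\calO{{\mathcal O}}
\DeclareMathOperator\Per{Per}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\sys{sys}
\DeclareMathOperator\area{area}
\DeclareMathOperator\Pic{Pic}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{opprob}[thm]{Open Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{The Levi problem for isoperiodic leaves}
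\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Isoperiodic foliation, Translation surfaces, Stein manifolds, Hodge norm, Type problem}

\begin{document}

\begin{abstract}
Given a partition $\mu$ of $2g-2$, the stratum $\calH(\mu)$ of one-forms with singularities of orders $\mu$ is foliated by the deformations that preserve the absolute periods. The leaves of this foliation are in general neither closed nor algebraic. We prove that every leaf is a Stein manifold, with no hypothesis on the genus, the partition or the periods. In contrast, a leaf of the whole Hodge bundle is holomorphically convex only if $g=2$ or if it parametrizes double covers of an elliptic curve. We also show that a leaf in a holomorphic stratum has the Liouville property for plurisubharmonic functions if and only if it is algebraic. In particular, this solves the type problem for the leaves of holomorphic strata with two zeros. Additionally, we prove that every holomorphic stratum becomes Stein once the homology of the surfaces is marked.
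\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\mu=(a_1,\dots,a_n,-b_1,\dots,-b_p)$ be a partition of $2g-2$, where $a_i,b_j\geq 1$, $n\geq1$ and $2g-2+n+p>0$. The \emph{stratum} $\calH(\mu)$ is the moduli space of pairs $(X,\omega)$, where $X$ is a compact Riemann surface of genus $g$ and $\omega$ is a one-form with zeros of orders $a_i$ and poles of orders $b_j$. We call the stratum \emph{holomorphic} if $p=0$ and \emph{meromorphic} otherwise. The holomorphic strata of genus $g$ partition the space $\Omega\calM_g$ of nonzero holomorphic one-forms, which we refer to as the \emph{Hodge bundle}.

A deformation of $(X,\omega)$ is \emph{isoperiodic} if the integrals of $\omega$ along closed loops remain constant. These deformations define a holomorphic foliation of each stratum, with leaves of dimension $n-1$, and a holomorphic foliation of $\Omega\calM_g$, with leaves of dimension $2g-3$. Along a leaf in a stratum, the relative periods between the zeros are local coordinates, well defined up to translation. A leaf is always endowed with its own manifold topology.

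The complex geometry of the leaves was investigated in \cite{McM} and \cite{CDF}. After marking the homology, the period matrix sends a leaf of $\Omega\calM_g$ to the intersection of the Jacobian locus with a copy of the Siegel space of genus $g-1$. This describes the marked leaves in genus two and three, whereas in higher genus the description involves the Schottky problem. Connectedness and dynamics of the leaves are studied in \cite{CDF} for the Hodge bundle and in \cite{Win} for strata.

The convexity properties of the ambient strata have also received much attention. Meromorphic strata and nonvarying holomorphic strata are affine by \cite{ChAff}. Holomorphic strata contain no complete curve by \cite{Gen}, and their Dolbeault cohomological dimension is bounded in \cite{Mon}. We refer to \cite{CY} for the problem of deciding which holomorphic strata are affine, and to \cite{Mul} for recent progress on complete curves in their projectivizations.

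The goal of this paper is to solve the corresponding problem for the leaves, that is, to decide which of them are Stein. To our knowledge, the answer was not known for the leaves of a general holomorphic stratum. Note that a leaf may return infinitely often to the same compact subset of the stratum, so that no continuous function on the stratum exhausts it.

\subsection{Main results}

In order to work with manifolds, we label the singularities and add a level three structure in the definition of $\calH(\mu)$. The usual leaves are quotients of ours by finite groups (see Section~\ref{sub:periods}). Our first result answers the question for all strata.

\begin{thm}\label{thm:Stein}
Every isoperiodic leaf of every stratum $\calH(\mu)$, holomorphic or meromorphic, is a Stein manifold.
\end{thm}

The meromorphic case follows quickly from \cite{ChAff}, so the content of the theorem lies in the holomorphic case. A sequence of differentials can leave every compact subset of a leaf in two ways. Either some saddle connection shrinks, or the differentials stay in a compact subset of the stratum while running through infinitely many plaques. In the second case, we use the integral cohomology classes that are fixed by the monodromy of the leaf. Their Hodge norms tend to infinity along the sequence, and they are plurisubharmonic.

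\begin{cor}\label{cor:topology}
Let $\calL$ be a leaf in a stratum of differentials with $n$ zeros. Then:
\begin{enumerate}
\item $\calL$ has the homotopy type of a CW complex of dimension at most $n-1$;
\item if $n\geq3$, then $\calL$ has exactly one end.
\end{enumerate}
\end{cor}

The answer changes when the zeros are allowed to collide. In the next statement, a leaf of the orbifold $\Omega\calM_g$ is identified with its underlying normal complex space.

\begin{thm}\label{thm:Hodge}
For $g\geq2$, a leaf of $\Omega\calM_g$ is not holomorphically convex, except in the following two cases, in which it is Stein:
\begin{enumerate}
\item $g=2$;
\item the differentials of the leaf are pulled back from an elliptic curve by covers of degree two.
\end{enumerate}
\end{thm}

Thus, for $g\geq3$, a typical leaf of the Hodge bundle is not Stein, and it becomes Stein when we remove the differentials with a multiple zero.

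Among Stein manifolds, the plane and the disk are distinguished by their bounded functions. We say that a connected complex manifold has the \emph{Liouville property} if every plurisubharmonic function on it that is bounded above is constant.

\begin{thm}\label{thm:Liouville}
For a leaf $\calL$ of a holomorphic stratum $\calH(\mu)$, the following are equivalent:
\begin{enumerate}
\item $\calL$ has the Liouville property;
\item there is a subgroup $\Lambda\subset H^1(X,\ZZ)$, fixed pointwise by the monodromy of $\calL$, such that $[\omega]\in\Lambda\otimes\CC$ and such that $\Lambda$ is a sub-Hodge structure whose Hodge decomposition is constant along $\calL$;
\item the inclusion identifies $\calL$ with a smooth closed algebraic subvariety of $\calH(\mu)$.
\end{enumerate}
\end{thm}

For $n=2$ zeros, the leaves are translation surfaces, and we obtain their conformal type.

\begin{cor}\label{cor:type}
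A leaf of a holomorphic stratum $\calH(a_1,a_2)$ is either a closed algebraic curve in the stratum, or a Riemann surface that admits a Green function. In particular, Brownian motion is transient on every leaf that is not algebraic.
\end{cor}

Finally, the proof of Theorem~\ref{thm:Stein} applies to the \emph{Torelli cover} $\widehat\calH(\mu)$ of a stratum, which parametrizes the differentials of $\calH(\mu)$ together with a symplectic basis of $H^1(X,\ZZ)$.

\begin{thm}\label{thm:Torelli}
For every holomorphic stratum, each connected component of $\widehat\calH(\mu)$ and of its projectivization $\widehat\calH(\mu)/\CC^*$ is a Stein manifold.
\end{thm}

\begin{rmk}
The Torelli cover has infinite degree. Our results do not decide whether a given holomorphic stratum is affine, nor whether its projectivization contains a complete curve.
\end{rmk}

\subsection{Organization of the paper}

\begin{itemize}
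\item In Section~\ref{sec:background}, we realize each leaf as a closed submanifold of a covering space of the stratum, and we state the results on Stein manifolds that we need.
\item In Section~\ref{sec:psh}, we study three plurisubharmonic functions, which come from flat geometry, algebraic geometry and Hodge theory.
\item In Section~\ref{sec:Levi}, we combine them to prove Theorem~\ref{thm:Stein}, Corollary~\ref{cor:topology} and Theorem~\ref{thm:Torelli}.
\item In Section~\ref{sec:Liouville}, we characterize the leaves with the Liouville property, proving Theorem~\ref{thm:Liouville} and Corollary~\ref{cor:type}.
\item In Section~\ref{sec:Hodge}, we study the leaves of the Hodge bundle near curves with an elliptic tail, and we prove Theorem~\ref{thm:Hodge}.
\end{itemize}

\section{Isoperiodic leaves and Stein manifolds}\label{sec:background}

\subsection{Period coordinates}\label{sub:periods}

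We write $\calH=\calH(\mu)$. Denote by $Z$ and $P$ the sets of zeros and poles of $\omega$, and by $\calM_{g,n+p}[3]$ the fine moduli space of smooth pointed curves with a level three structure. The stratum $\calH$ is a smooth quasi-projective variety. It is a $\CC^*$-bundle over a locally closed subvariety $\PP\calH$ of $\calM_{g,n+p}[3]$.

The class of $\omega$ in $H^1(X\setminus P,Z;\CC)$ provides local coordinates on $\calH$, called \emph{period coordinates}. In these coordinates, the plaques of the isoperiodic foliation are the fibers of the surjective linear map
$$H^1(X\setminus P,Z;\CC)\longrightarrow H^1(X\setminus P,\CC),$$
whose kernel has dimension $n-1$. We denote by $[\omega]$ the class of $\omega$ in $H^1(X\setminus P,\CC)$.

Forgetting the labels and the level structure replaces a leaf by its quotient under a finite group. A finite quotient of a Stein manifold is a Stein space. Hence Theorem~\ref{thm:Stein} also holds for the complex spaces underlying the usual orbifold leaves.

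In a holomorphic stratum, the \emph{area}
$$\area(X,\omega)=\frac{\rm i}{2}\int_X\omega\wedge\overline\omega$$
depends only on $[\omega]$. It is therefore constant along each leaf.

\subsection{Leaves as closed submanifolds}\label{sub:cover}

Let $\calL$ be a leaf with a base point $(X,\omega)$. The group $\pi_1(\calL)$ acts on $H^1(X\setminus P,\ZZ)$ by monodromy.

\begin{defn}
A subgroup $\Lambda\subset H^1(X\setminus P,\ZZ)$ is \emph{admissible} for $\calL$ if it is fixed pointwise by $\pi_1(\calL)$ and if $[\omega]\in\Lambda\otimes\CC$.
\end{defn}

The group $\Lambda_\calL$ of all fixed integral classes is admissible. Indeed, $[\omega]$ is fixed by the definition of a leaf, and the fixed subspace of a set of integral matrices is defined over $\QQ$.

Let $\Lambda$ be admissible, with basis $\alpha_1,\dots,\alpha_r$. The $\alpha_j$ extend to flat sections over all of $\calL$, and we have $[\omega]=\sum_jc_j\alpha_j$ on $\calL$ for some constants $c_j\in\CC$. Let $\calH^{(r)}\to\calH$ be the covering space whose fiber over $(X,\omega)$ is the discrete set $H^1(X\setminus P,\ZZ)^r$. We set
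$$\mathcal Z=\Big\{(X,\omega,\beta_1,\dots,\beta_r)\in\calH^{(r)}\ \Big|\ [\omega]=\sum_{j=1}^rc_j\beta_j\Big\}.$$

\begin{lem}\label{lem:closed}
The set $\mathcal Z$ is a closed complex submanifold of $\calH^{(r)}$. The map
$$(X,\omega)\longmapsto(X,\omega,\alpha_1,\dots,\alpha_r)$$
is a biholomorphism from $\calL$ onto a connected component of $\mathcal Z$.
\end{lem}

\begin{proof}
Over a ball in period coordinates, the classes $\beta_j$ are constant on each sheet of $\calH^{(r)}$. Hence $\mathcal Z$ meets each sheet in the empty set or in the lift of a single plaque. This proves the first claim, and shows that the map of the statement is an injective local biholomorphism to $\mathcal Z$.

Consider a path in $\mathcal Z$ starting in the image of $\calL$. Its projection to $\calH$ is locally contained in plaques, so it is a path in $\calL$. The classes $\beta_j$ and $\alpha_j$ are flat along this path and agree at its origin, so they agree everywhere. The path thus stays in the image of $\calL$, which is therefore a connected component.
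\end{proof}

\subsection{Stein manifolds}\label{sub:Stein}

A continuous function on a complex manifold is \emph{strictly plurisubharmonic} if it is locally the sum of a plurisubharmonic function and a smooth function with positive definite Levi form. A function $\rho$ is an \emph{exhaustion} if the sets $\{\rho\leq C\}$ are compact. We use the following classical results.

\begin{thm}\label{thm:classical}
Let $M$ be a connected complex manifold of dimension $m$.
\begin{enumerate}
\item If $M$ has a continuous strictly plurisubharmonic exhaustion, then $M$ is Stein \cite{Nar}.
\item If $M$ is Stein, then so is every connected covering space of $M$ \cite{Ste}.
\item If $M$ is Stein, then it has the homotopy type of a CW complex of dimension at most $m$ \cite{AF}.
\item If $M$ is Stein and is the total space of a holomorphic principal $\CC^*$-bundle, then the base of this bundle is Stein \cite{Sno}.
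\end{enumerate}
\end{thm}

We also recall that Stein spaces are holomorphically convex. Moreover, if a sequence in a holomorphically convex space leaves every compact subset, then some holomorphic function is unbounded along it.

\section{Three plurisubharmonic functions}\label{sec:psh}

In this section, $\calH$ is a holomorphic stratum.

\subsection{The shortest saddle connection}

A \emph{saddle connection} of $(X,\omega)$ is a geodesic segment for the flat metric $|\omega|$ that joins two zeros, possibly equal, and has no zero in its interior. We denote by $\sys(X,\omega)$ the length of the shortest one. It is a continuous positive function on $\calH$. By the compactness criterion for strata (see \cite{MS}), for all $\epsilon,C>0$,
\begin{equation}\label{eq:compact}
\{\sys\geq\epsilon\}\cap\{\area\leq C\}\quad\text{is a compact subset of }\calH.
\end{equation}
The criterion is usually stated for surfaces of unit area. The form \eqref{eq:compact} follows by scaling, because $\sys\geq\epsilon$ gives an embedded cone of radius $\epsilon/2$ around each zero, and hence a lower bound on the area.

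The next observation is the principle behind \cite{Gen}. Inverse lengths of saddle connections also enter the exhaustion functions of \cite{Mon}.

\begin{lem}\label{lem:sys}
The function $1/\sys$ is plurisubharmonic on $\calH$.
\end{lem}

\begin{proof}
Fix $x_0\in\calH$ and a shortest saddle connection of $x_0$. It persists in a neighborhood of $x_0$, where its period $z$ is a nonvanishing holomorphic function. We have $1/\sys\geq|1/z|$ in this neighborhood, with equality at $x_0$. Hence $1/\sys$ satisfies the sub-mean value inequality on all small holomorphic disks centered at $x_0$. Since it is continuous, it is plurisubharmonic.
\end{proof}

\subsection{Regular functions on strata}

Strict plurisubharmonicity will come from the following consequence of the tautological relations of \cite{ChTaut}. We include the short argument.

\begin{lem}\label{lem:quasiaffine}
There is an algebraic embedding $f\colon\calH\to\CC^N$ onto a locally closed subvariety. In particular, $|f|^2$ is a smooth strictly plurisubharmonic function on $\calH$.
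\end{lem}

\begin{proof}
Let $\pi\colon\mathcal X\to\calH$ be the universal curve, with relative canonical bundle $K$, and let $z_1,\dots,z_n$ be the disjoint sections given by the zeros. Set $K_{\log}=K(z_1+\dots+z_n)$. The universal differential is a section of $K$ with divisor $\sum a_iz_i$, so $K_{\log}\cong\calO(\sum(a_i+1)z_i)$. The residue trivializes $z_i^*K_{\log}$. Therefore
$$\kappa_1:=\pi_*\big(c_1(K_{\log})^2\big)=\sum_{i=1}^n(a_i+1)\,c_1(z_i^*K_{\log})=0$$
in $\Pic(\calH)\otimes\QQ$.

On the other hand, $\kappa_1$ is ample on $\overline\calM_{g,n}$ by \cite{Cor}, hence on $\calM_{g,n}[3]$ and on its locally closed subvariety $\PP\calH$. Its pullback by the affine morphism $\calH\to\PP\calH$ is still ample. It follows that $\calO_\calH$ is ample, which means that $\calH$ is quasi-affine.
\end{proof}

\subsection{Hodge norms}

Every class $\alpha\in H^1(X,\RR)$ is the imaginary part of the class of a unique holomorphic one-form $\varphi_\alpha$. Its \emph{Hodge norm} is defined by
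$$\|\alpha\|^2=\frac{\rm i}{2}\int_X\varphi_\alpha\wedge\overline{\varphi_\alpha}.$$
The subharmonicity of Hodge norms of flat classes is well known (see for instance \cite{For}). We need a stronger form, which yields a function that is bounded above. Its analog for extremal lengths is proved in \cite{LS}.

\begin{lem}\label{lem:Hodge}
Consider a holomorphic family of compact Riemann surfaces over a connected complex manifold $B$, and a nonzero flat section $\alpha$ of the local system $H^1(X,\RR)$.
\begin{enumerate}
\item The functions $-1/\|\alpha\|^2$ and $\|\alpha\|^2$ are plurisubharmonic on $B$.
\item If $\|\alpha\|$ is constant, then the class $[\varphi_\alpha]$ is flat.
\end{enumerate}
\end{lem}

\begin{proof}
Both statements are local, so we assume that $B$ is a ball. Choose a flat symplectic basis $A_1,\dots,A_g,B_1,\dots,B_g$ of $H_1(X,\RR)$ such that $\alpha$ vanishes on every $A_i$. Let $v\in\RR^g$ be the constant nonzero vector with entries $\alpha(B_i)$. Let $\omega_1,\dots,\omega_g$ be the holomorphic one-forms dual to the $A_i$, and let $\tau$ be the matrix of their periods along the $B_i$. It is symmetric, it depends holomorphically on the point of $B$, and $Y=\operatorname{Im}\tau$ is positive definite.

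For $c\in\RR^g$, the form $\sum c_i\omega_i$ has periods $c$ and $\tau c$. Hence $\varphi_\alpha=\sum c_i\omega_i$ with $c=Y^{-1}v$, and $\|\alpha\|^2=c^{t}Yc=v^{t}Y^{-1}v$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:min}
\frac1{\|\alpha\|^2}=\min\big\{x^{t}Yx\ \big|\ x\in\RR^g,\ x^{t}v=1\big\},
\end{equation}
and the minimum is attained only at $x=c/\|\alpha\|^2$. For fixed $x$, the function $x^{t}Yx$ is pluriharmonic. Thus $u=-1/\|\alpha\|^2$ is a continuous supremum of pluriharmonic functions, so it is plurisubharmonic. So is $\|\alpha\|^2=-1/u$, because $t\mapsto-1/t$ is convex and increasing for $t<0$. This proves (1).

Now suppose that $\|\alpha\|$ is constant, and let $x_0$ be the minimizer in \eqref{eq:min} at some point of $B$. The pluriharmonic function $x_0^{t}Yx_0$ attains its minimum at this point, so it is constant. Hence $x_0$ is the minimizer at every point, and $c=\|\alpha\|^2x_0$ is constant. The holomorphic vector $\tau c$ has constant imaginary part $v$, so it is also constant. All the periods of $\varphi_\alpha$ are therefore constant, which proves (2).
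\end{proof}

On the covering space $\calH^{(r)}$ of Section~\ref{sub:cover}, we define
$$h(X,\omega,\beta_1,\dots,\beta_r)=\sum_{j=1}^r\|\beta_j\|^2.$$
This function is continuous, and it is plurisubharmonic by Lemma~\ref{lem:Hodge}.

\begin{lem}\label{lem:proper}
For every $C>0$, the projection $\{h\leq C\}\to\calH$ is proper.
\end{lem}

\begin{proof}
Let $D$ be a compact ball in a chart of $\calH$. Over $D$, the Hodge norms are bounded below by a fixed norm on $H^1(X,\RR)$. A bounded subset of a lattice is finite, so only finitely many sheets of $\calH^{(r)}$ over $D$ meet the closed set $\{h\leq C\}$. The part of this set lying over $D$ is thus compact.
\end{proof}

\section{The Levi problem in strata}\label{sec:Levi}

\subsection{An exhaustion at bounded area}

For a holomorphic stratum, we pull back $\sys$ and $f$ to $\calH^{(r)}$ and we set
$$\rho=\frac1{\sys}+|f|^2+h.$$

\begin{prop}\label{prop:exhaustion}
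The function $\rho$ is positive, continuous and strictly plurisubharmonic on $\calH^{(r)}$. For every $C>0$, the set $\{\rho\leq C\}\cap\{\area\leq C\}$ is compact.
\end{prop}

\begin{proof}
The first claim follows from Lemmas~\ref{lem:sys}, \ref{lem:quasiaffine} and~\ref{lem:Hodge}. The three terms of $\rho$ are nonnegative, so $\rho\leq C$ implies $\sys\geq1/C$ and $h\leq C$. By \eqref{eq:compact}, the closed set of the statement lies over a compact subset of $\calH$. It is then compact by Lemma~\ref{lem:proper}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Stein} and its consequences}

\begin{proof}[Proof of Theorem~\ref{thm:Stein}]
By Lemma~\ref{lem:closed}, applied to $\Lambda_\calL$, we can regard the leaf $\calL$ as a closed connected submanifold of $\calH^{(r)}$.

Suppose first that the stratum is holomorphic. The area is constant on $\calL$. By Proposition~\ref{prop:exhaustion}, the restriction of $\rho$ to $\calL$ is a continuous strictly plurisubharmonic exhaustion. Hence $\calL$ is Stein by Theorem~\ref{thm:classical}~(1).

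Suppose now that the stratum is meromorphic. It is proved in \cite{ChAff} that a projectivized stratum of one-forms with at least one pole is affine. Our variety $\calH$ is a $\CC^*$-bundle over a finite cover of such a stratum, so it is affine as well. By Theorem~\ref{thm:classical}~(2), the connected component of $\calH^{(r)}$ containing $\calL$ is Stein, and so is its closed submanifold $\calL$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:topology}]
The leaf has complex dimension $m=n-1$, so (1) follows from Theorem~\ref{thm:classical}~(3). If $m\geq2$, then $2m-1>m$, and Poincar\'e duality gives
$$H^1_c(\calL,\ZZ)\cong H_{2m-1}(\calL,\ZZ)=0.$$
A connected manifold with this property has at most one end. Since a Stein manifold of positive dimension is not compact, $\calL$ has exactly one.
\end{proof}

\begin{rmk}
If $\mathcal N$ is a closed analytic subset of $\calH$, then $\mathcal N\cap\calL$ is a closed analytic subset of $\calL$, and hence a Stein space. Theorem~\ref{thm:Stein} therefore also applies to isoperiodic deformations inside any closed subvariety of a stratum.
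\end{rmk}

\subsection{The Torelli cover}

\begin{proof}[Proof of Theorem~\ref{thm:Torelli}]
The space $\widehat\calH(\mu)$ is a union of connected components of $\calH^{(2g)}$. The coordinates $u_1,\dots,u_g,v_1,\dots,v_g$ of $[\omega]$ in the marked symplectic basis are holomorphic functions on it. By the Riemann bilinear relations,
$$\area=\sum_{i=1}^g\operatorname{Im}(\overline{u_i}v_i)\leq\sum_{i=1}^g\big(|u_i|^2+|v_i|^2\big).$$
Proposition~\ref{prop:exhaustion} shows that $\rho+\sum(|u_i|^2+|v_i|^2)$ is a continuous strictly plurisubharmonic exhaustion. We conclude by parts (1) and (4) of Theorem~\ref{thm:classical}.
\end{proof}

\section{The Liouville property and algebraic leaves}\label{sec:Liouville}

In this section, we show that the functions $-1/\|\alpha\|^2$, for $\alpha\in\Lambda_\calL$, suffice to detect the failure of the Liouville property.

\begin{proof}[Proof of Theorem~\ref{thm:Liouville}]
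We first prove that (1) implies (2), with $\Lambda=\Lambda_\calL$. Let $\alpha\in\Lambda_\calL$ be nonzero. By Lemma~\ref{lem:Hodge}~(1), the negative function $-1/\|\alpha\|^2$ is plurisubharmonic on $\calL$, so it is constant. By Lemma~\ref{lem:Hodge}~(2), the class $[\varphi_\alpha]$ is flat. It is defined on the whole leaf, so it is fixed by the monodromy and belongs to $\Lambda_\calL\otimes\CC$. The Hodge components of $\alpha$ are $[\varphi_\alpha]/2{\rm i}$ and its conjugate. Thus $\Lambda_\calL$ is a sub-Hodge structure with constant Hodge decomposition.

\smallskip
Next, we prove that (2) implies (3). We apply Lemma~\ref{lem:closed} to the admissible group $\Lambda$, with basis $\alpha_1,\dots,\alpha_r$, and we identify $\calL$ with a component of $\mathcal Z\subset\calH^{(r)}$. The classes $[\varphi_{\alpha_j}]$ are flat, so $h$ is constant on $\calL$. By Lemma~\ref{lem:proper}, the injective immersion $\calL\to\calH$ is proper. It is therefore an embedding onto a closed complex submanifold. It remains to show that its image is constructible, because a constructible set that is closed in the analytic topology is Zariski closed.

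The Hodge structure $\Lambda$ is polarized by the intersection form, so there is an abelian variety $A$ with $H^1(A,\ZZ)=\Lambda$. Let $\theta$ be the holomorphic one-form on $A$ whose class is $[\omega]\in\Lambda^{1,0}$. Neither $A$ nor $\theta$ depends on the point of $\calL$. For $(X,\omega)\in\calL$, integrating the forms of $\Lambda^{1,0}$ from the first zero $z_1$ defines a morphism $\phi\colon X\to A$. It satisfies
\begin{equation}\label{eq:maps}
\phi(z_1)=0\qquad\text{and}\qquad\phi^*\theta=\omega,
\end{equation}
and it induces the inclusion $\Lambda\subset H^1(X,\ZZ)$. These morphisms vary holomorphically along $\calL$. In particular, they all have the same degree $d$ with respect to a fixed ample line bundle on $A$.

Let $T$ be the scheme parametrizing a point $(X,\omega)$ of $\calH$ together with a morphism $\phi\colon X\to A$ of degree $d$ satisfying \eqref{eq:maps}. It is a closed subscheme of a relative scheme of morphisms of fixed degree, so it is of finite type. We have constructed a continuous map $\calL\to T$, and we denote by $T_0$ the connected component containing its image. The map
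$$T\longrightarrow\calH^{(r)},\qquad(X,\omega,\phi)\longmapsto(X,\omega,\phi^*\alpha_1,\dots,\phi^*\alpha_r)$$
is continuous, and it takes values in $\mathcal Z$ by \eqref{eq:maps}. It therefore sends $T_0$ into the component $\calL$ of $\mathcal Z$. Consequently, the image of the algebraic morphism $T_0\to\calH$ is exactly $\calL$. This image is constructible by Chevalley's theorem.

\smallskip
Finally, we prove that (3) implies (1). Choose a smooth projective compactification of the connected smooth variety $\calL$. A plurisubharmonic function that is bounded above extends across the boundary, which is a proper analytic subset. The extension is constant by the maximum principle.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:type}]
For a Riemann surface, the existence of a nonconstant negative subharmonic function is equivalent to the existence of a Green function, and to the transience of Brownian motion. The claim is thus the case $n=2$ of Theorem~\ref{thm:Liouville}.
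\end{proof}

\begin{ex}
Suppose that the absolute periods of $\omega$ generate a lattice in $\CC$. Then $\omega$ is pulled back from an elliptic curve $E$, and condition (2) of Theorem~\ref{thm:Liouville} holds for the image of $H^1(E,\ZZ)$. The leaf is a Hurwitz space of covers of $E$, and it has the Liouville property.

Suppose instead that $n\geq2$ and that the period homomorphism $H_1(X,\ZZ)\to\CC$ is injective. Then every admissible group has finite index in $H^1(X,\ZZ)$. Condition (2) would force the period matrix to be constant along the leaf. By the Torelli theorem, $(X,\omega)$ would then be constant, which is impossible since the leaf has dimension $n-1$. Such a leaf never has the Liouville property.
\end{ex}

\section{Leaves of the Hodge bundle}\label{sec:Hodge}

The goal of this section is to prove Theorem~\ref{thm:Hodge}. We show that, outside the two exceptional cases, a leaf accumulates on curves with an elliptic tail, and that holomorphic functions extend across these curves. The second step adapts to a leaf the classical argument, based on the Satake compactification, by which holomorphic functions on $\calM_g$ are constant for $g\geq3$.

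\subsection{Period characters}

Let $H$ be a unimodular symplectic lattice of rank $2g$. For $z,w\in\CC$, we write $z\wedge w=\operatorname{Im}(\overline zw)$. The \emph{volume} of a homomorphism $\chi\colon H\to\CC$ is
$$\vol(\chi)=\sum_{i=1}^g\chi(A_i)\wedge\chi(B_i),$$
where $(A_i,B_i)$ is any symplectic basis. Suppose that $\vol(\chi)>0$, so that $\chi(H)$ spans $\CC$ over $\RR$. If $\chi(H)$ is a lattice, the \emph{degree} $\deg(\chi)$ is the quotient of $\vol(\chi)$ by the covolume of this lattice. Otherwise, $\chi(H)$ has rank at least three, and we set $\deg(\chi)=\infty$.

Let $\calS_g$ be the Torelli space of curves $X$ of genus $g$ marked by a symplectic isomorphism $H\cong H_1(X,\ZZ)$, and let $\Omega\calS_g$ be the bundle of nonzero holomorphic one-forms over it. The period map
$$\Per\colon\Omega\calS_g\longrightarrow\operatorname{Hom}(H,\CC)$$
is a holomorphic submersion, because multiplication by $\omega$ is injective from $H^0(X,K_X)$ to $H^0(X,K_X^2)$. A leaf of $\Omega\calM_g$ is the quotient of a connected component of a fiber of $\Per$ by its stabilizer in ${\rm Sp}(H)$. We say that $\chi$ is \emph{realizable} if it lies in the image of $\Per$. For $g=1$, this means that $\vol(\chi)>0$. In higher genus, we use the following two results.

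\begin{thm}\label{thm:HauptCDF}
Let $g\geq2$ and let $\chi\colon H\to\CC$ be a homomorphism.
\begin{enumerate}
\item It is realizable if and only if $\vol(\chi)>0$ and $\deg(\chi)\geq2$ \cite{Hau}.
\item If $\vol(\chi)>0$ and $3\leq\deg(\chi)\leq\infty$, then $\Per^{-1}(\chi)$ is connected \cite{CDF}.
\end{enumerate}
\end{thm}

\subsection{Splitting off a torus}

Decompositions of the following kind are a basic tool in \cite{CDF}. We prove the version that we need.

\begin{lem}\label{lem:splitting}
Suppose that $g\geq3$, $\vol(\chi)>0$ and $\deg(\chi)\geq3$. Then there is a unimodular symplectic sublattice $S\subset H$ of rank two such that $\chi|_S$ and $\chi|_{S^\perp}$ are both realizable.
\end{lem}

\begin{proof}
We first assume that $d=\deg(\chi)$ is finite. Let $(e_1,e_2)$ be a positive basis of the lattice $\chi(H)$, and write $\chi=\xi_1e_1+\xi_2e_2$. The elements $\xi_1,\xi_2$ of the dual symplectic lattice $H^*$ span a saturated sublattice of rank two, and $\langle\xi_1,\xi_2\rangle=d$.

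We recall why all such pairs are equivalent under ${\rm Sp}(H)$. By saturation and unimodularity, there is $\eta\in H^*$ with $\langle\xi_1,\eta\rangle=1$ and $\langle\xi_2,\eta\rangle=0$. The vector $\xi_2-d\eta$ lies in the orthogonal complement $W$ of $\xi_1$ and $\eta$. Since $\xi_2$ is primitive and $d>1$, this vector equals $cv$ with $v$ primitive and $\gcd(c,d)=1$. As $W$ has rank at least four, there is $w\in W$ orthogonal to $v$ such that $v,w$ are part of a basis of $W$. Replacing $\eta$ by $\eta+w$ preserves both pairings, and it replaces $\xi_2-d\eta$ by the primitive vector $cv-dw$. After this change, $\xi_1$, $\eta$ and $\xi_2-d\eta$ are part of a symplectic basis of $H^*$, which proves the equivalence.

We can therefore choose a symplectic basis of $H$ in which
$$\chi(A_1)=\chi(A_2)=\chi(A_3)=e_1,\qquad\chi(B_1)=\chi(B_2)=e_2,\qquad\chi(B_3)=(d-2)e_2,$$
and in which $\chi$ vanishes on the other basis vectors. For $S=\ZZ A_1\oplus\ZZ B_1$, both restrictions have positive volume, and $\chi|_{S^\perp}$ has degree $d-1\geq2$. They are realizable by Theorem~\ref{thm:HauptCDF}~(1).

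\smallskip
We now assume that $\chi(H)$ has rank $r\geq3$, and we set $K=\ker\chi$. At most one real line through the origin meets $\chi(H)$ in a subgroup of rank greater than $r/2$. Avoiding finitely many proper subspaces, we can thus choose a primitive vector $a\in H$ such that:
\begin{itemize}
\item $\chi(a)\neq0$, and $\chi(H)\cap\RR\chi(a)$ has rank at most $r/2$;
\item if $K\neq0$, then $a$ is not orthogonal to $K$.
\end{itemize}
Define $\ell\colon H\to\RR$ by $\ell(x)=\chi(a)\wedge\chi(x)$. Its image has rank at least $r/2$. If $K\neq0$, then $a^\perp+K$ has finite index in $H$, so $\ell(a^\perp)$ has rank at least $\lceil r/2\rceil\geq2$. If $K=0$, then $r=2g$ and $\ell(a^\perp)$ has rank at least $g-1\geq2$. In both cases, $\ell(a^\perp)$ is dense in $\RR$.

The vectors $b$ with $\langle a,b\rangle=1$ form a coset of $a^\perp$, so one of them satisfies
\begin{equation}\label{eq:volume}
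0<\ell(b)<\vol(\chi).
\end{equation}
For $S=\ZZ a\oplus\ZZ b$, the restrictions of $\chi$ to $S$ and $S^\perp$ then have the positive volumes $\ell(b)$ and $\vol(\chi)-\ell(b)$. It remains to ensure that $\chi(S^\perp)$ has rank at least three. This is automatic if $r\geq5$.

If $r\leq4$, then $K$ has rank at least two, so there is a nonzero $k\in K\cap a^\perp$. It is not a multiple of $a$, since $\chi(a)\neq0$. Hence there is $b_0$ with $\langle a,b_0\rangle=1$ and $\langle b_0,k\rangle\neq0$. Take an integer $M>|\langle b_0,k\rangle|$. Since $\ell(Ma^\perp)$ is dense, we can choose $b\in b_0+Ma^\perp$ satisfying \eqref{eq:volume}. Then $\langle b,k\rangle\neq0$, so $k\notin S^\perp$, and $S^\perp+\ZZ k$ has finite index in $a^\perp$. It follows that $S^\perp+K$ has finite index in $H$, and $\chi(S^\perp)$ has rank $r\geq3$.
\end{proof}

\subsection{Extension across elliptic tails}

Let $\calS_g^{\rm ct}$ be the Torelli space of marked stable curves of compact type. It is a complex manifold, locally isomorphic to the Kuranishi spaces of these curves (see \cite{Hai}). We denote by $\Delta=\calS_g^{\rm ct}\setminus\calS_g$ its boundary. The bundle of one-forms and the map $\Per$ extend holomorphically over $\calS_g^{\rm ct}$. So does the map $\tau$ to the Siegel space $\mathfrak h_g$ given by the period matrix.

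\begin{prop}\label{prop:extension}
Suppose that $g\geq3$, $\vol(\chi)>0$ and $\deg(\chi)\geq3$. There is a sequence in $F=\Per^{-1}(\chi)\subset\Omega\calS_g$ whose underlying curves converge to a singular stable curve, and along which every holomorphic function on $F$ is bounded.
\end{prop}

\begin{proof}
Let $F^{\rm ct}$ be the space of marked curves of compact type endowed with a holomorphic one-form with periods $\chi$. Such a form is determined by its periods, so $F^{\rm ct}$ injects into $\calS_g^{\rm ct}$. We keep the notation $\Delta$ and $\tau$ for the pullbacks to $F^{\rm ct}$.

Choose $S$ as in Lemma~\ref{lem:splitting}. Let $(E,\omega_1)$ and $(Y,\omega_2)$ be marked differentials, of genus $1$ and $g-1$, that realize $\chi|_S$ and $\chi|_{S^\perp}$. Attaching the origin of $E$ to a varying point $q\in Y$ defines a compact connected subset $\Gamma\subset F^{\rm ct}$. Since $Y$ has genus at least two, $\Gamma$ is a curve.

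Near a point of $\Gamma$, the boundary of $\calS_g^{\rm ct}$ is a smooth hypersurface, which parametrizes the deformations of the two pointed components. Over this hypersurface, $\Per$ is the product of the period maps of the two components. It is a submersion at the points of $\Gamma$, because $\omega_1$ and $\omega_2$ are nonzero. Hence, in a neighborhood of $\Gamma$, the space $F^{\rm ct}$ is smooth of dimension $2g-3$, and it meets $\Delta$ in a smooth hypersurface whose curves have exactly two components, of genus $1$ and $g-1$.

The map $\tau$ is constant on $\Gamma$. We claim that $\Gamma$ is open and closed in the corresponding fiber. A principally polarized abelian variety decomposes uniquely into indecomposable factors, and Jacobians of smooth curves are indecomposable. By the Torelli theorem, every curve in the fiber is thus obtained by attaching $E$ to $Y$, and the markings of the components are the given ones up to sign. The sign on $E$ is induced by an automorphism. Changing the sign on $Y$ gives a compact family which is equal to $\Gamma$ if $Y$ is hyperelliptic, and disjoint from $\Gamma$ otherwise. This proves the claim.

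Choose a small relatively compact neighborhood $W$ of $\Gamma$ in $F^{\rm ct}$ whose boundary $\partial W$ does not meet this fiber. Set $V=\mathfrak h_g\setminus\tau(\partial W)$ and $U=W\cap\tau^{-1}(V)$. Then $U$ is a neighborhood of $\Gamma$, and $\tau\colon U\to V$ is proper. Let $\sigma\colon U\to U'$ be the first map of its Stein factorization. It is proper, its fibers are the connected components of those of $\tau$, and $U'$ is normal because $U$ is smooth (see \cite{GR} for these facts and for the extension theorem used below).

By the Torelli theorem, a fiber of $\tau$ that contains a smooth curve is finite and does not meet $\Delta$. Therefore $\sigma$ restricts to a biholomorphism
$$U\setminus\Delta\ \cong\ U'\setminus\sigma(U\cap\Delta),$$
and $U'$ has pure dimension $2g-3$. On the other hand, moving the node along the component of genus $g-1$ changes neither the periods nor $\tau$. Hence $\sigma$ contracts a curve through every point of the hypersurface $U\cap\Delta$. The analytic subset $\sigma(U\cap\Delta)$ thus has codimension at least two in the normal space $U'$.

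By the Riemann extension theorem, every holomorphic function on $U\setminus\Delta$ extends to $U'$, and hence to $U$. Any sequence in $U\setminus\Delta\subset F$ that converges to a point of $\Gamma$ has the required properties.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Hodge}}

\begin{proof}[Proof of Theorem~\ref{thm:Hodge}]
Let $\calL$ be a leaf of $\Omega\calM_g$, and let $\chi$ be the period character of one of its points, for some marking. We have $\deg(\chi)\geq2$, with equality exactly in case (2) of the statement.

If $g=2$, then $\calL$ is a connected Riemann surface with a nonconstant holomorphic map to the affine coarse moduli space of curves of genus two. It is therefore not compact, and every noncompact Riemann surface is Stein.

If $\deg(\chi)=2$, then the zeros of each differential of $\calL$ are the ramification points of a double cover, so they are simple. The leaf is then a finite quotient of a leaf of $\calH(1,\dots,1)$, and it is Stein by Theorem~\ref{thm:Stein}.

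In the remaining cases, we have $g\geq3$ and $\deg(\chi)\geq3$. By Theorem~\ref{thm:HauptCDF}~(2), the leaf $\calL$ is a quotient of the whole fiber $F=\Per^{-1}(\chi)$. Consider the image in $\calL$ of the sequence given by Proposition~\ref{prop:extension}. It leaves every compact subset of $\calL$, because the underlying curves leave every compact subset of $\calM_g$. Every holomorphic function on $\calL$ pulls back to $F$, so it is bounded along this sequence. Hence $\calL$ is not holomorphically convex.
\end{proof}

We end with two questions that our arguments do not answer.

\begin{opprob}
Decide whether every leaf of a holomorphic stratum that is not algebraic carries a nonconstant bounded holomorphic function. Theorem~\ref{thm:Liouville} only provides a plurisubharmonic function that is bounded above.
\end{opprob}

\begin{opprob}
Determine the leaves $\calL$ for which the bound of Corollary~\ref{cor:topology} is attained in homology, that is, for which $H_{n-1}(\calL,\ZZ)\neq0$.
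\end{opprob}

\end{document}
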